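\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\def\ep{\varepsilon}\def\de{\delta}\def\ka{\kappa}\def\om{\omega}
\def\si{\sigma}\def\sb{\bar\sigma}\def\FF{\mathcal F}\def\II{\mathcal I}
\def\Var{\operatorname{Var}}\def\dist{\operatorname{dist}}

\begin{document}

\title{A necessary and sufficient condition for the continuity of local times of Gaussian processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the majorizing measure condition which governs the continuity of local times of L\'evy processes is also necessary and sufficient for Gaussian processes and fields with stationary increments, under regularity conditions on the spectral density. When the condition fails, the local time is almost surely unbounded. The result covers nearly differentiable real processes, where it closes the logarithmic gap left by Cuzick and DuPreez. It also covers fields in the critical dimension and Brownian motion on critical Cantor sets.
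\end{abstract}

\section{Introduction}

Let $X=\{X(t),t\in R^N\}$ be a measurable process with values in $R^d$, and let $\mu$ be a probability measure on $T=[0,1]^N$. The local time of $X$ on a Borel set $B\subseteq T$ is the function $L(\cdot,B)$, when it exists, that satisfies
\begin{equation}
\mu\{t\in B: X(t)\in A\}=\int_A L(x,B)\,dx
\end{equation}
for all Borel sets $A$. It is jointly continuous if $(x,t)\mapsto L(x,[0,t])$ has a continuous version on $R^d\times T$.

For Markov processes the known criteria for joint continuity are criteria for the continuity of Gaussian processes. Given a metric $\rho$ and a probability measure $\nu$ on a compact set $K$, set
\begin{equation}\label{J}
J_\rho(a)=\sup_{x\in K}\int_0^a\Big(\log\frac1{\nu(B_\rho(x,u))}\Big)^{1/2}du .
\end{equation}
For a L\'evy process, with $\rho$ determined by the second moments of the local time, the condition $J_\rho(0+)=0$ is sufficient by Barlow and Hawkes \cite{BH} and necessary by Barlow \cite{Bar}. Marcus and Rosen \cite{MR92} prove the corresponding equivalence for strongly symmetric Markov processes. Sufficiency without symmetry is due to Eisenbaum and Kaspi \cite{EK} and, by means of permanental processes, to Marcus and Rosen \cite{MR13}; see also \cite{MR15}. Each of these proofs depends on the Markov property.

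The other classical theory of local times concerns Gaussian processes. Starting with Berman \cite{B69,B73}, it has produced many sufficient conditions for joint continuity; see \cite{Pitt,GH,CD,Xiao}. Cuzick and DuPreez \cite{CD} obtain spectral conditions that are within logarithmic factors of the best possible ones. As far as we know, no analogue of Barlow's theorem has been found. In this paper we prove one. The answer is again given by (\ref{J}), although there is no Markov property and no isomorphism theorem.

Let the coordinates of $X$ be independent copies of a mean zero Gaussian process $X_1$ with stationary increments and spectral density $f$, so that
\begin{equation}
\si^2(t):=E(X_1(t)-X_1(0))^2=\int_{R^N}|e^{i\om\cdot t}-1|^2f(\om)\,d\om .
\end{equation}
We write $a\asymp b$ when $a/b$ lies between two positive constants. We assume that the one-dimensional marginals of $\mu$ have no atoms and that
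\begin{equation}\label{hom}
\mu(B(t,r))\asymp m(r),\qquad t\in\operatorname{supp}\mu,\quad 0<r\le1,
\end{equation}
where $m$ is nondecreasing and $m(2r)\le Cm(r)$. For Lebesgue measure, $m(r)=r^N$.

We compare $f$ with
\begin{equation}
g(\om)=h^N\tau^2(h),\qquad h=1\wedge|\om|^{-1},
\end{equation}
where $\tau$ is a positive measurable function of one of two kinds.
\begin{itemize}
\item[(A)] For some $0<\alpha\le\beta<1$,
\[
c(r/s)^\beta\le \tau(r)/\tau(s)\le C(r/s)^\alpha,\qquad 0<r\le s\le1.
\]
In this case set $\sb=\tau$.
\item[(B)] $N=d=1$, $\mu$ is Lebesgue measure and $\tau^2(r)=r^2\ell(\log (e/r))$, where $\ell$ is nondecreasing and $\ell(2k)\le C\ell(k)$. In this case set $\sb^2(r)=\tau^2(r)\log(e/r)$.
\end{itemize}
Case (A) includes every regularly varying $\tau$ with index in $(0,1)$, in all dimensions. Case (B) is the critical case for real processes. The two comparisons that we use are
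\begin{align}
f(\om)&\ge c\,g(\om),\qquad \om\in R^N,\label{low}\\
f(\om)&\le C g(\om),\qquad |\om|\ge1.\label{up}
\end{align}
When both hold, $\si(t)\asymp\sb(|t|)$ near zero. Define
\begin{equation}
\ka(r)=\int_0^r\frac{m(s)}{\sb^{\,d}(s)}\,\frac{ds}s .
\end{equation}
Under (\ref{low}) and (\ref{up}), $\ka(1)<\infty$ is the usual energy condition for the existence of a local time in $L^2(dx\times P)$; see \cite{B69,GH}. We assume throughout that $\ka(1)<\infty$.

\begin{theorem}\label{t1}
Suppose that (\ref{low}) holds and that
\begin{equation}\label{test}
\int_0^1\frac{\ka^{1/2}(r)}{r(\log 1/r)^{1/2}}\,dr<\infty .
\end{equation}
Then $X$ has a jointly continuous local time almost surely. So does $X+U$, for any measurable process $U$ independent of $X$.
\end{theorem}

\begin{theorem}\label{t2}
Suppose that (\ref{low}) and (\ref{up}) hold and that the integral in (\ref{test}) is infinite. Then for each Borel set $B\subseteq T$ with $\mu(B)>0$,
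\begin{equation}
\operatorname*{ess\,sup}_{x\in R^d}L(x,B)=\infty\qquad\mbox{a.s.}
\end{equation}
\end{theorem}

To state these results in the form that they have for Markov processes, set
\begin{equation}\label{rho}
\rho^2(x,y)=\int_{R^d}E\big(L(x+z,T)-L(y+z,T)\big)^2dz .
\end{equation}
In (\ref{J}) let $K$ be the unit ball of $R^d$ and $\nu$ normalized Lebesgue measure.

\begin{corollary}\label{c1}
Under (\ref{low}) and (\ref{up}) the following are equivalent:
\begin{itemize}
\item[(i)] $X$ has a jointly continuous local time almost surely;
\item[(ii)] $L(\cdot,T)$ is essentially bounded with positive probability;
\item[(iii)] (\ref{test}) holds;
\item[(iv)] $\lim_{a\to0}J_\rho(a)=0$;
\item[(v)] the stationary Gaussian process on $R^d$ with $L^2$ metric $\rho$ has a continuous version.
\end{itemize}
\end{corollary}

For real processes the test is particularly simple. Recall that Berman's condition for the existence of a square integrable local time is $\int_0^1dt/\si(t)<\infty$.

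\begin{corollary}\label{c2}
In case (B), under (\ref{low}) and (\ref{up}), the local time is jointly continuous if and only if
\begin{equation}\label{simple}
\int_0^1\frac{dt}{(t\,\si(t))^{1/2}}<\infty .
\end{equation}
\end{corollary}

\begin{example}
In each of the following cases the local time is square integrable for the whole stated range of $\gamma$. It is almost surely unbounded whenever it is not jointly continuous.
\begin{enumerate}
\item Let $N=d=1$ and $f(\om)\asymp(1+|\om|)^{-3}\log^\gamma(2+|\om|)$, with $\gamma>1$. The local time is jointly continuous if and only if $\gamma>3$.
\item Let $d>N$, let $\mu$ be Lebesgue measure, and let $f\asymp g$ with $\tau(r)=r^{N/d}\log^\gamma(e/r)$ and $\gamma>1/d$. The local time is jointly continuous if and only if $\gamma>2/d$.
\item Let $X$ be linear Brownian motion and $\mu$ a Cantor measure with $m(r)=r^{1/2}\log^{-\gamma}(e/r)$, $\gamma>1$. The local time is jointly continuous if and only if $\gamma>2$. For such $\gamma$ the image of the Cantor set has interior points. Kaufman \cite{Kauf} proves the existence of interior points for sets of dimension greater than $1/2$; see also \cite{K85}.
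\end{enumerate}
\end{example}

The proofs reveal the process one scale at a time, rather than in the order of time. The conditional expectations of the local time then form a martingale whose increments are sums of nearly independent positive terms. Theorem \ref{t1} follows from a moment bound for these terms. The main point is Theorem \ref{t2}. There we attach to each level $x$ a Riesz product that favors visits to $x$ at every scale. These products raise the local time without limit, and yet they decorrelate in $x$ fast enough for some level to follow them.

Several of the tools are borrowed. Finite range decompositions, and the second moment method for products of independent weights, come from Kahane's multiplicative chaos \cite{Kchaos}. The use of test functions to bound conditional variances goes back to \cite{Pitt,CD}, and the accumulation of gains over scales is modeled on Fernique's lower bound for stationary processes \cite{F}. Berman's local nondeterminism fails in case (B), and Lemmas \ref{l1} and \ref{l2} provide a substitute that loses no logarithm.

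We do not characterize continuity for arbitrary Gaussian processes. Theorem \ref{t2} uses both spectral bounds, and we do not treat nearly differentiable fields with $N=d\ge2$.

\section{Some basic estimates}

In this section we assume only (\ref{low}). The constants $c,C$ may change from line to line. We extend $m,\tau,\sb$ to $r>1$ by their values at $1$. In both cases, with $\alpha=1/2$ in case (B), the functions $\tau\le\sb$ satisfy
\begin{equation}\label{reg}
c\,\frac rs\le\frac{\tau(r)}{\tau(s)}\le C\Big(\frac rs\Big)^{\alpha},\qquad
c\,\frac rs\le\frac{\sb(r)}{\sb(s)}\le C\Big(\frac rs\Big)^{\alpha},\qquad 0<r\le s\le1.
\end{equation}
In case (B) we take $m(r)=r$. Then, with $k=\log(e/r)$,
\begin{equation}\label{kB}
\ka(r)=\int_k^\infty(y\ell(y))^{-1/2}dy\ge c\,(k/\ell(k))^{1/2}.
\end{equation}

Let $W$ be an $R^d$ valued white noise on $R^N\times(0,1]$ with control measure $s^{-N-1}du\,ds$. Fix a smooth function $\varphi\ge0$, not identically zero, with support in $(-1/2,1/2)^N$. Define
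\begin{equation}
Z_\de(t)=c_0\int_{R^N\times(0,\de]}\tau(s)\,\varphi\Big(\frac{t-u}s\Big)\,W(du,ds),\qquad 0\le\de\le1 .
\end{equation}
Each coordinate of $Z_\de$ is stationary and has a nonnegative covariance. Its variance $v(\de)$ and spectral density $f_\de$ satisfy
\begin{equation}\label{fde}
v(\de)\asymp\tau^2(\de),\qquad
f_\de(\om)=\frac{c_0^2}{(2\pi)^N}\int_0^\de\tau^2(s)s^N|\hat\varphi(s\om)|^2\frac{ds}s\asymp h^N\tau^2(h),
\end{equation}
where $h=\de\wedge|\om|^{-1}$. This follows from (\ref{reg}), since $\hat\varphi(0)\neq0$ and $\hat\varphi$ decreases rapidly.

By (\ref{low}) we can choose $c_0$ so that $f_1\le f$. Then $X$ has the same increments, in law, as $Y+Z_1$. Here $Y$ is independent of $W$, $Y(0)=0$, and the coordinates of $Y$ are independent Gaussian processes with spectral density $f-f_1$. Adding a random constant to a process only translates its local time. We may therefore assume that
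\begin{equation}
X=Y+Z_1 .
\end{equation}
In this section and the next, $Y$ can be any measurable process independent of $W$. This accounts for the process $U$ in Theorem \ref{t1}.

Let $\FF_\de$ be generated by $Y$ and the restriction of $W$ to $\{s>\de\}$, and set $V_\de=X-Z_\de$. Let $p_v$ be the $N(0,vI_d)$ density. For $\de,\ep\ge0$ with $\de+\ep>0$, define
\begin{equation}
L_{\de,\ep}(x,B)=\int_Bp_{v(\de)+\ep}(x-V_\de(t))\,\mu(dt),\qquad L_\de=L_{\de,0}.
\end{equation}
For fixed $\ep$ this is a martingale as $\de$ decreases. Note that $L_{0,\ep}(\cdot,B)$ is the convolution of $p_\ep$ with the occupation measure.

In the next two lemmas $Z$ denotes one coordinate of $Z_\de$. In case (B) set
\[
\Psi(h,r)=h^2\big(1+\log(r/h)\big)\,\ell(\log(e/h)),\qquad 0<h\le r\le1.
\]

\begin{lemma}\label{l1}
Let $S$ be a finite set and $t\notin S$. Then
\begin{equation}\label{lnd}
\Var(Z(t)\mid Z(s),s\in S)\ge c\,\tau^2(\de\wedge\dist(t,S)).
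\end{equation}
In case (B), suppose that $s\in S$, that $h=|t-s|\le r\le\de$, and that the other points of $S$ are at distance at least $r$ from both $s$ and $t$. Then the left-hand side of (\ref{lnd}) is at least $c\,\Psi(h,r)$.
\end{lemma}

\begin{proof}
Let $u$ be a smooth function of compact support with $u(t)=1$ and $u=0$ on $S$. For any real numbers $a_s$,
\[
1=(2\pi)^{-N}\int\hat u(\om)\Big(e^{i\om\cdot t}-\sum_{s\in S} a_se^{i\om\cdot s}\Big)d\om .
\]
By the Cauchy--Schwarz inequality the conditional variance is at least $c/\|u\|^2$, where $\|u\|^2=\int|\hat u|^2/f_\de$.

Let $r_0=\de\wedge\dist(t,S)$. By (\ref{reg}) and (\ref{fde}),
\[
1/f_\de(\om)\le Cr_0^{-N}\tau^{-2}(r_0)(1+r_0|\om|)^{N+2}.
\]
Take $u$ to be a fixed bump function, centered at $t$ and scaled to radius $r_0$. Then $\|u\|^2\le C\tau^{-2}(r_0)$, which gives (\ref{lnd}).

The second assertion follows from (\ref{lnd}) when $r\le16h$. Otherwise let $n=\lfloor\frac12\log_2(r/h)\rfloor$, $r_i=2^ih$ and $r_*=r_{n-1}$, so that $2r_*\le r\wedge h^{1/2}$. Fix a smooth function $\psi$ supported in $(-2,2)$ with $\psi(y)=y$ on $[-1,1]$. Take
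\[
u(y)=\frac1{n(t-s)}\sum_{i=0}^{n-1}r_i\,\psi\Big(\frac{y-s}{r_i}\Big).
\]
Then $u(t)=1$, $u=0$ on $S$, and $nh|\hat u(\om)|\le C\sum_i r_i^2(1+r_i|\om|)^{-5}$. Write $\ell_0=\ell(\log(e/h))$. Since $r_*\le h^{1/2}$, we have $\ell(\log(e/r_*))\ge c\ell_0$. Up to constant factors we therefore have the following upper bounds:
\[
\begin{array}{c|ccc}
&|\om|\le1/r_*&1/r_*\le|\om|\le1/h&|\om|\ge1/h\\ \hline
nh|\hat u(\om)|&r_*^2&|\om|^{-2}&h^2(h|\om|)^{-5}\\
\ell_0/f_\de(\om)&r_*^{-3}&|\om|^3&|\om|^3
\end{array}
\]
The three ranges contribute $O(1)$, $O(n)$ and $O(1)$ to $n^2h^2\ell_0\|u\|^2$. Hence $\|u\|^{-2}\ge c\,nh^2\ell_0\ge c\Psi(h,r)$.
\end{proof}

\begin{lemma}\label{l2}
Let $D(t_1,\dots,t_q)$ be the determinant of the covariance matrix of $Z(t_1),\dots,Z(t_q)$, divided by $v(\de)$. If $Q$ is a cube of side $\de$ and $t_1\in Q$, then for $q\ge2$,
\begin{equation}\label{det}
\int_{Q^{q-1}}D^{-d/2}(t_1,\dots,t_q)\,\mu(dt_2)\cdots\mu(dt_q)\le q!\,(C\ka(\de))^{q-1}.
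\end{equation}
\end{lemma}

\begin{proof}
For any ordering of the points, $D$ is the product of the variances of the last $q-1$ variables, each conditioned on those before it.

In case (A), summing over dyadic shells and using (\ref{hom}) gives
\[
\int_Q\tau^{-d}(\de\wedge|t-s|)\,\mu(dt)\le C\ka(\de)\qquad\mbox{for all }s .
\]
By (\ref{lnd}), integration in $t_l$ costs at most $C(l-1)\ka(\de)$. Integrating in $t_q,\dots,t_2$ gives (\ref{det}).

In case (B), arrange the points as $x_0<\dots<x_{q-1}$ and let $g_i=x_i-x_{i-1}$. We may assume that these gaps are distinct. Consider the nearest longer gap to the left of $g_i$ and the nearest longer gap to its right. Call the shorter of those that exist the parent of $g_i$, and denote its length by $g_i^+$. For the longest gap set $g_i^+=\de$. This makes the gaps into a binary tree, their Cartesian tree, and there are at most $4^{q-1}$ such trees.

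Order the points by taking $x_0$ first, and then the $x_i$ in decreasing order of $g_i$. When $x_i$ is reached, let $s$ be the nearest earlier point on its left. Then $h=x_i-s\ge g_i$, and every other earlier point is at distance at least $g_i^+$ from both $s$ and $x_i$. By Lemma \ref{l1}, the conditional variance of $Z(x_i)$ is at least $c\Psi(h\wedge g_i^+,g_i^+)$. For $g\le h\le r$, the growth condition on $\ell$ gives
\[
\Psi(g,r)\le C(g/h)^2(1+\log(h/g))^{C}\,\Psi(h,r)\le C\Psi(h,r).
\]
Therefore
\begin{equation}
D\ge c^{q-1}\prod_{i=1}^{q-1}\Psi(g_i,g_i^+).
\end{equation}
With $k=\log(e/r)$ and $r\le\de$, splitting the integral at $2k$ and using (\ref{kB}), we get
\[
\int_0^r\Psi^{-1/2}(g,r)\,dg=\int_k^\infty\big((1+y-k)\ell(y)\big)^{-1/2}dy\le C\ka(r)\le C\ka(\de).
\]
Fix one of the $q!$ arrangements of $t_1,\dots,t_q$ and one tree. The change of variables from $t_2,\dots,t_q$ to the gaps has Jacobian one. Integrate each $g_i$ over $(0,g_i^+)$, children before parents. This gives at most $(C\ka(\de))^{q-1}$, and (\ref{det}) follows.
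\end{proof}

By the $\de$-grid we mean the partition of $R^N$ into the cubes $\de(z+[0,1)^N)$, $z\in\mathbb Z^N$. The residue of $z$ modulo $2$ divides it into $2^N$ parity classes. For a cube $I$ of the grid, let $I^*$ be the concentric cube of side $2\de$. The cubes $I^*$ of one class do not overlap, and the values of $Z_\de$ on $I$ depend only on the noise in $I^*\times(0,\de]$.

\begin{lemma}\label{l3}
Let $0\le\eta<\de\le1$, $\ep\ge0$ and $\eta+\ep>0$. If $B$ lies in a cube of side $\de$, then
\begin{equation}\label{mom}
E\big(L^q_{\eta,\ep}(x,B)\mid\FF_\de\big)\le q!\,(C\ka(\de))^{q-1}L_{\de,\ep}(x,B),\qquad q\ge1 .
\end{equation}
For every Borel set $B\subseteq T$,
\begin{equation}\label{var}
\Var\big(L_{\eta,\ep}(x,B)\mid\FF_\de\big)\le C\ka(\de)L_{\de,\ep}(x,B).
\end{equation}
Moreover, for $\eta>0$ and $u>0$, with conditional probability at least $1-2^{N+1}e^{-u}$ given $\FF_\de$,
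\begin{equation}\label{bern}
|L_\eta(x,B)-L_\de(x,B)|\le C\big((u\ka(\de)L_\de(x,B))^{1/2}+u\ka(\de)\big).
\end{equation}
\end{lemma}

\begin{proof}
First take $\eta=0$ and $\ep>0$. The left-hand side of (\ref{mom}) is the integral over $B^q$ of the density of $(Z_\de(t_l)+\ep^{1/2}\zeta_l)_{l\le q}$ at $(x-V_\de(t_l))_{l\le q}$, where the $\zeta_l$ are independent standard normal vectors. Condition on the first of these $q$ vectors. Adding the $\zeta_l$ only increases conditional covariances, so the density is at most
\[
p_{v(\de)+\ep}(x-V_\de(t_1))\,D^{-d/2}(t_1,\dots,t_q).
\]
Lemma \ref{l2} now gives (\ref{mom}). Jensen's inequality extends it to $\eta>0$, and we may then let $\ep\to0$.

For general $B$, write $L_{\eta,\ep}(x,B)$ as the sum of $\xi_I=L_{\eta,\ep}(x,B\cap I)$ over the $\de$-grid. Given $\FF_\de$, the terms in one parity class are independent. Thus (\ref{var}) follows from (\ref{mom}) with $q=2$. Also by (\ref{mom}), for $|\lambda|\le c/\ka(\de)$,
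\[
E\big(e^{\lambda(\xi_I-E(\xi_I|\FF_\de))}\mid\FF_\de\big)\le\exp\big(C\lambda^2\ka(\de)E(\xi_I\mid\FF_\de)\big).
\]
Chernoff's bound, applied to each class, gives (\ref{bern}).
\end{proof}

Finally, define $\de_j$ by $\ka(\de_j)=2^{-j}\ka(1)$. Set $k_j=\log(1/\de_j)$ and $\Delta_j=k_{j+1}-k_j$. The integral in (\ref{test}) is comparable to $\sum_j2^{-j/2}(k_{j+1}^{1/2}-k_j^{1/2})$. Since $\Delta_j^{1/2}\le k_{j+1}^{1/2}\le\sum_{i\le j}\Delta_i^{1/2}$, we see that
\begin{equation}\label{sums}
(\ref{test})\iff\sum_j(2^{-j}k_{j+1})^{1/2}<\infty\iff\sum_j(2^{-j}\Delta_j)^{1/2}<\infty .
\end{equation}

\section{Proof of Theorem \ref{t1}}

Fix $R<\infty$. Let $F_j(x,t)=L_{\de_j}(x,[0,t])$, and let $\|\cdot\|$ be the supremum norm on $\{|x|\le R\}\times T$. Each $F_j$ is continuous.

Since $v(\de)\ge c\de^2$, the kernels defining $F_j$ and $F_{j+1}$, and their gradients, are bounded by $C\de_{j+1}^{-d-1}$. Take a net in $x$ of mesh $2^{-j}\de_{j+1}^{d+1}$. In each coordinate of $t$ take a net whose intervals have at most this mass under the corresponding marginal of $\mu$. The product net has at most $\exp(C(1+j+k_{j+1}))$ points, and it determines $\|F_{j+1}-F_j\|$ to within $C2^{-j}$.

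Apply (\ref{bern}) at each point of the net, with $u_j=C'(1+j+k_{j+1})$ and $C'$ large. By the Borel--Cantelli lemma, almost surely for all large $j$,
\begin{equation}
\|F_{j+1}-F_j\|\le e_j(1+\|F_j\|),\qquad e_j=C\big((2^{-j}u_j)^{1/2}+2^{-j}u_j\big).
\end{equation}
By (\ref{sums}), $\sum e_j<\infty$. It follows first that $\|F_j\|$ is bounded, and then that $F_j$ converges uniformly. As $R$ is arbitrary, $F_j$ converges locally uniformly to a continuous function $F$.

For $\psi$ continuous with compact support, martingale convergence gives
\[
\int\psi(x)F_j(x,t)\,dx=E\Big(\int_{[0,t]}\psi(X(s))\,\mu(ds)\Bigm|\FF_{\de_j}\Big)\longrightarrow\int_{[0,t]}\psi(X(s))\,\mu(ds)\qquad\mbox{a.s.}
\]
Using countable dense sets of $\psi$ and $t$, we see that $F$ is a jointly continuous local time. \qed

\section{Proof of Theorem \ref{t2}}

We now also assume (\ref{up}). Splitting the integral for $\si^2(t)$ at $|\om|=1$ and at $|\om|=1/|t|$, and using Lemma \ref{l1} with $\de=1$ for the lower bound, we get
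\begin{equation}\label{sig}
\si(t)\asymp\sb(|t|),\qquad |t|\le N^{1/2}.
\end{equation}

Fix $B$ with $\mu(B)>0$. Suppose, contrary to the theorem, that for some $K_0$ the event
\[
G=\{L(x,B)\le K_0\mbox{ for almost all }x\}
\]
has positive probability. We begin by selecting the scales at which we change the measure. Set $\theta(r)=m(r)\tau^{-d}(r)$.

\begin{lemma}\label{l4}
There are $\ep_n\downarrow0$ and $b_n\ge1$ such that, with $\ka_n=\ka(\ep_n)$,
\begin{gather}
\ka_{n+1}\le\ka_n/4,\qquad b_n\ka_n\le C,\qquad\sum_n(b_n\ka_n)^{1/2}=\infty,\label{s1}\\
\sum_{i\le n}b_i\le\log(1/\ep_n),\qquad\theta(\ep_n)\le C\ka_nb_n^{-1/2}.\label{s2}
\end{gather}
\end{lemma}

\begin{proof}
Consider the indices $j\ge1$ with $\Delta_j\ge2$, and for these set $b'_j=(\Delta_j\wedge2^j)/2$. The omitted indices contribute a finite amount to the last sum in (\ref{sums}). Hence $\sum(2^{-j}b_j')^{1/2}=\infty$.

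For each such $j$ there is an $r_j$ with
\[
k_j+\Delta_j/2\le\log(1/r_j)\le k_{j+1},\qquad\theta(r_j)\le C2^{-j}\Delta_j^{-1/2}.
\]
In case (A) this holds because the integral of $\theta(r)\,dr/r$ over this range is at most $\ka(\de_j)$. In case (B) any point of the range will do, by (\ref{kB}).

We have $\sum_{i\le j}b_i'\le\log(1/r_j)$ and $\ka(\de_{j+1})\le\ka(r_j)\le\ka(\de_j)$. Keep one residue class of $j$ modulo $3$ along which the series still diverges, and relabel $(r_j,b_j')$ as $(\ep_n,b_n)$.
\end{proof}

From now on $\FF_n$, $V_n$ and $L_n(x)$ stand for $\FF_{\ep_n}$, $V_{\ep_n}$ and $L_{\ep_n}(x,B)$. Let
\[
\Omega_n=\{P(G\mid\FF_n)\ge1/2\},\qquad K=2K_0+1 .
\]
By martingale convergence $1_{\Omega_n}\to1_G$ almost surely. We claim that for all large $n$,
\begin{equation}\label{bdd}
\sup_xL_n(x)\le K\qquad\mbox{a.s. on }\Omega_n .
\end{equation}
Indeed, if the supremum exceeds $K$, then $y:=L_{\ep_n,\ep}(x,B)>K$ for some rational $x$ and $\ep>0$. On $G$ we have $L_{0,\ep}(x,B)\le K_0\le y/2$. By (\ref{var}) and Chebyshev's inequality, $P(G\mid\FF_n)\le C\ka_n/y$, which is less than $1/2$ for large $n$.

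Let $\II_n$ consist of the cubes that meet $T$ in a parity class of the $\ep_n$-grid. We choose the class so that these cubes carry at least $2^{-N}$ of the mass of $B$. Let $t_I$ be the center of $I$, and set $r_n=\ep_n^{\alpha/2}$. For a constant $K_1$ and $I\in\II_n$, define
\begin{align}
\xi_I(x)&=L_{\ep_{n+1}}(x,B\cap I),\\
\eta_I(x)&=\big(\xi_I(x)\wedge K_1\ka_n\big)\,1\{|x-V_n(t_I)|\le r_n\},\\
H_n(x)&=\ka_n^{-1}\sum_{I\in\II_n}E\big(\eta_I(x)\xi_I(x)\mid\FF_n\big).
\end{align}
Clearly $0\le H_n\le K_1L_n$. The function $H_n$ measures how much the local time increases when we favor large values of the $\eta_I$.

\begin{lemma}\label{l5}
There are $c_1>0$, $K_1<\infty$ and a ball $D\subset R^d$ such that for all large $n$, and all $A\in\FF_n$ with $P(A)\ge P(G)/2$,
\begin{equation}
E\Big(1_A\int_DH_n(x)\,dx\Big)\ge c_1 .
\end{equation}
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{energy}
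\sum_{I\in\II_n}E\Big(1_A\int_{R^d}\xi_I^2(x)\,dx\Big)\ge c_2\ka_n ,
\end{equation}
with $c_2>0$ independent of $n$ and $A$. We have
\[
E\Big(\int\xi_I^2\,dx\Bigm|\FF_n\Big)=\iint_{(B\cap I)^2}p_{w(s-t)}(V_n(s)-V_n(t))\,\mu(ds)\mu(dt).
\]
Here $w(u)$ is $2v(\ep_{n+1})$ plus the variance of the increment over $u$ of one coordinate of $Z_{\ep_n}-Z_{\ep_{n+1}}$. By (\ref{sig}), $w(u)\le C\sb^2(|u|\vee\ep_{n+1})$. Since $Z_{\ep_{n+1}}$ has a nonnegative covariance, $w(u)$ is at least the variance of the corresponding increment of $Z_{\ep_n}$.

In case (A) let $\ep_n'=\ep_n$. In case (B) let $\ep_n'$ be the largest number $2^{-i}\ep_n$ not exceeding $\ep_n^{1+\zeta}$, where $\zeta>0$ is fixed. By (\ref{kB}), in this case
\[
\ka_n-\ka(\ep_n')\le C\Big(\zeta+\frac1{\log(e/\ep_n)}\Big)\ka_n .
\]
So for $\zeta$ small and $n$ large, $\ka(\ep_n')\ge\ka_n/2$ in both cases. In both cases Lemma \ref{l1} gives $w(s-t)\ge c\sb^2(|s-t|)$ whenever $s$ and $t$ lie in the same cube of the $\ep_n'$-grid.

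By (\ref{sig}), $E|V_n(s)-V_n(t)|^2\le C\sb^2(|s-t|)$. We can therefore choose $M$, depending on $P(G)$, so that the event
\[
A\cap\{|V_n(s)-V_n(t)|\le M\sb(|s-t|)\}
\]
has probability at least $P(G)/4$. It follows that for such $s$ and $t$,
\[
E\big(1_A\,p_{w(s-t)}(V_n(s)-V_n(t))\big)\ge c\,\sb^{-d}(|s-t|\vee\ep_{n+1})\ge c\sum_r\sb^{-d}(r)\,1\{s\sim_rt\}.
\]
Here $r$ runs over the numbers $2^{-i}\ep_n'$, $i\ge0$, that are at least $\ep_{n+1}$, and $s\sim_rt$ means that $s$ and $t$ lie in the same cube of the $r$-grid. The last inequality holds because $\sb^{-d}(r)$ decreases geometrically as $r$ increases, by (\ref{reg}).

By (\ref{hom}), at most $C/m(r)$ cubes of the $r$-grid meet the support of $\mu$. By the Cauchy--Schwarz inequality, the pairs $s\sim_rt$ in $B\cap\bigcup_{I\in\II_n}I$ have $\mu\times\mu$ measure at least $c\,m(r)\mu^2(B)$. The left-hand side of (\ref{energy}) is thus at least
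\[
c\sum_rm(r)\sb^{-d}(r)\ge c\,(\ka(\ep_n')-\ka_{n+1})\ge c\,\ka_n/4 .
\]
This proves (\ref{energy}).

Next we remove the truncations. Let $N_I$ be the $\FF_n$ measurable set of $x$ for which $x\notin D$ or $|x-V_n(t_I)|>r_n$. Then
\[
1_D\,\eta_I\xi_I\ge\xi_I^2-\frac{\xi_I^3}{K_1\ka_n}-1_{N_I}\xi_I^2 .
\]
Apply (\ref{mom}) with $q=3$ and $q=2$ to the last two terms. Given $\FF_n$, the density of $X(t)$ is $p_{v(\ep_n)}(\cdot-V_n(t))$. Therefore
\[
E\Big(1_A\int_DH_n\,dx\Big)\ge c_2-\frac C{K_1}-C\sup_{I\in\II_n,\,t\in I\cap T}P(X(t)\in N_I).
\]
We have $\sup_{t\in T}E|X(t)|^2<\infty$. For $t\in I$, (\ref{reg}) and (\ref{sig}) give $E|X(t)-V_n(t_I)|^2\le C\ep_n^{2\alpha}=o(r_n^2)$. The lemma follows with $c_1=c_2/2$ when $K_1$, $D$ and $n$ are large.
\end{proof}

Fix $c_1$, $K_1$ and $D$. Set
\[
\gamma^2=\frac\alpha{4K_1K},\qquad\lambda_n=\gamma(b_n/\ka_n)^{1/2},\qquad a_n=\lambda_n\ka_n .
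\]
By (\ref{s1}) the $a_n$ are bounded and $\sum a_n=\infty$. Let $\bar\eta_I=E(\eta_I\mid\FF_n)$ and consider the Riesz products
\begin{equation}\label{riesz}
R_n(x)=\prod_{I\in\II_n}\Big(1+\lambda_n1_{\Omega_n}\big(\eta_I(x)-\bar\eta_I(x)\big)\Big).
\end{equation}
Given $\FF_n$, the factor indexed by $I$ has mean one and depends only on the noise in $I^*\times(\ep_{n+1},\ep_n]$. In particular the factors are conditionally independent.

Since $\bar\eta_I\le\mu(I)\sup p_{v(\ep_n)}\le C\theta(\ep_n)$, it follows from (\ref{s2}) that
\begin{equation}\label{factor}
\mbox{each factor in (\ref{riesz}) lies in }[1-\om_n,\,1+K_1a_n],\qquad\om_n:=C\ka_n^{1/2}.
\end{equation}
The sequence $\om_n$ is summable. Thus the factors can be appreciably larger than one, but hardly smaller. This is what allows the gains at different scales to accumulate.

Take $n_0$ so large that (\ref{bdd}) and Lemma \ref{l5} hold for $n\ge n_0$, that $P(\Omega_{n_0})\ge P(G)/2$, and that $\om_{n_0}<1$ and $\prod_{n\ge n_0}(1-\om_n)^{2^N}\ge1/2$. Given $S>0$, choose $n_1$ with
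\[
S\le\sum_{n_0\le n<n_1}a_n\le S+\sup_n a_n .
\]
Set $A=\Omega_{n_0}$ and $M(x)=\prod_{n_0\le n<n_1}R_n(x)$. For a random function $\Phi\ge0$ write
\[
\langle\Phi\rangle=E\Big(1_A\int_DM(x)\Phi(x)\,dx\Big).
\]
When $\Phi$ is $\FF_n$ measurable, the factors $R_i$ with $i\ge n$ can be omitted from $M$.

\begin{lemma}\label{l6}
There are constants $C$ and $C_S$, independent of $n_0$, such that for $n_0\le n\le n_1$,
\begin{equation}\label{three}
E\Big(\int_DM(x)\,dx\Big)^2\le C,\qquad\langle H_n\rangle\ge c_1/2,\qquad\langle L_n^2\rangle\le C_S .
\end{equation}
Furthermore, for $n_0\le n<n_1$,
\begin{equation}\label{drift}
\langle L_{n+1}\rangle\ge(1-\om_n)^{2^N}\langle L_n\rangle+a_n\langle1_{\Omega_n}H_n\rangle .
\end{equation}
\end{lemma}

\begin{proof}
If $|x-y|>2r_n$, then for each $I$ one of the indicators in $\eta_I(x)$ and $\eta_I(y)$ vanishes. Hence $E(R_n(x)R_n(y)\mid\FF_n)=1$.

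For all $x$, (\ref{bdd}) gives
\[
1_{\Omega_n}\sum_IE(\eta_I^2(x)\mid\FF_n)\le1_{\Omega_n}K_1\ka_nL_n(x)\le K_1K\ka_n .
\]
Therefore, for all $x$ and $y$,
\[
E(R_n(x)R_n(y)\mid\FF_n)=\prod_I\big(1+\lambda_n^21_{\Omega_n}\operatorname{Cov}(\eta_I(x),\eta_I(y)\mid\FF_n)\big)\le e^{\alpha b_n/4}.
\]
By (\ref{s2}), the sum of the $b_n$ with $2r_n\ge|x-y|$ is at most $(2/\alpha)\log^+(2/|x-y|)$. Consequently
\begin{equation}
E\big(M(x)M(y)\big)\le1\vee(2/|x-y|)^{1/2}.
\end{equation}
This is integrable on $D\times D$, which gives the first inequality in (\ref{three}).

For the other two, let $\Phi\ge0$ be a function of $\FF_{n_0}$ measurable variables and of the noise at scales in $(\ep_n,\ep_{n_0}]$. Suppose that, for each $n_0\le i<n$, the noise at scales in $(\ep_{i+1},\ep_i]$ on which $\Phi$ depends lies over a fixed set that meets at most $q$ of the cubes $I^*$, $I\in\II_i$. We claim that
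\begin{equation}\label{local}
\prod_{n_0\le i<n}(1-\om_i)^q\,E\Phi\le E\Big(\Phi\prod_{n_0\le i<n}R_i(x)\Big)\le\prod_{n_0\le i<n}(1+K_1a_i)^q\,E\Phi .
\end{equation}
To see this, condition on $\FF_{n-1}$. The factors of $R_{n-1}(x)$ that belong to the other cubes are independent of $\Phi$ and of the remaining factors, and so they integrate to one. The remaining factors are bounded by (\ref{factor}). Since $E(\Phi\mid\FF_{n-1})$ has the same form as $\Phi$, we get (\ref{local}) by induction.

Each summand of $1_AH_n(x)$ is determined by $1_A$ and the values of $V_n$ on one cube of side $\ep_n$. At stage $i<n$ it involves the noise over a cube of side at most $2\ep_i$, so (\ref{local}) applies with $q=2^N$. Together with Lemma \ref{l5}, this gives $\langle H_n\rangle\ge c_1/2$.

Similarly, $L_n^2(x)$ is an integral of functions of the values of $V_n$ at two points. By (\ref{local}) with $q=2^{N+1}$,
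\[
\langle L_n^2\rangle\le C_S\int EL_n^2(x)\,dx .
\]
The last integral is bounded uniformly in $n$, by (\ref{var}) with $\de=1$.

Finally, let $P_n(t)=p_{v(\ep_n)}(x-V_n(t))$. As above, for every $t$,
\[
E(R_n(x)P_{n+1}(t)\mid\FF_n)\ge(1-\om_n)^{2^N}P_n(t).
\]
If $t\in I\in\II_n$, only the factor indexed by $I$ is involved, and we have the better bound
\[
E(R_n(x)P_{n+1}(t)\mid\FF_n)\ge(1-\om_n)P_n(t)+\lambda_n1_{\Omega_n}E(\eta_I(x)P_{n+1}(t)\mid\FF_n).
\]
Integrating over $t\in B$ gives
\[
E(R_nL_{n+1}\mid\FF_n)\ge(1-\om_n)^{2^N}L_n+a_n1_{\Omega_n}H_n ,
\]
and (\ref{drift}) follows.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{t2}]
Use the Cauchy--Schwarz inequality twice, together with (\ref{three}). For $n_0\le n\le n_1$,
\[
\langle1_{\Omega_n^c}L_n\rangle\le\langle L_n^2\rangle^{1/2}\Big(E\Big(1_{A\setminus\Omega_n}\int_DM\,dx\Big)\Big)^{1/2}
\le C_S'\sup_{i\ge n_0}P^{1/4}(\Omega_{n_0}\setminus\Omega_i)=:\epsilon(n_0).
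\]
For fixed $S$, $\epsilon(n_0)\to0$ as $n_0\to\infty$, because $1_{\Omega_n}\to1_G$. Since $H_n\le K_1L_n$, we have
\[
\langle1_{\Omega_n}H_n\rangle\ge c_1/2-K_1\epsilon(n_0).
\]
Iterating (\ref{drift}), for large $n_0$,
\begin{equation}
\langle L_{n_1}\rangle\ge\frac S2\Big(\frac{c_1}2-K_1\epsilon(n_0)\Big).
\end{equation}
On the other hand, by (\ref{bdd}) and the fact that $EM(x)=1$,
\begin{equation}
\langle L_{n_1}\rangle\le K|D|+\epsilon(n_0).
\end{equation}
Letting $n_0\to\infty$ we get $c_1S/4\le K|D|$. The constants $c_1$, $K$ and $D$ do not depend on $S$, which is arbitrary. This contradiction shows that $P(G)=0$ for every $K_0$.
\end{proof}

\section{Further considerations of Theorems \ref{t1} and \ref{t2}}

\begin{proof}[Proof of Corollary \ref{c1}]
By (\ref{sig}), $X$ has a continuous version. A continuous local time therefore has compact support, and (i) implies (ii). Theorem \ref{t2} shows that (ii) implies (iii), and Theorem \ref{t1} that (iii) implies (i).

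By Plancherel's theorem, $\rho(x,y)=\rho_0(|x-y|)$, where
\[
\rho_0^2(h)=2\iint(2\pi\si^2(s-t))^{-d/2}\big(1-e^{-h^2/2\si^2(s-t)}\big)\,\mu(ds)\mu(dt).
\]
The function $\rho_0$ is continuous and strictly increasing. It follows from (\ref{hom}), (\ref{reg}) and (\ref{sig}) that
\[
\iint_{|s-t|\le r}\si^{-d}(s-t)\,\mu(ds)\mu(dt)\asymp\ka(r),\qquad c|t|\le\si(t)\le C|t|^\alpha .
\]
Restricting the integral for $\rho_0^2$ to $|s-t|\le h^{1/\alpha}$, or splitting it at $|s-t|=h^{1/2}$, gives
\[
c\,\ka(h^{1/\alpha})\le\rho_0^2(h)\le C\ka(h^{1/2})+Ch,\qquad 0<h\le1.
\]
Convergence in (\ref{test}) is not affected when $\ka(r)$ is replaced by $\ka(r^a)$, $a>0$. Therefore (iii) is equivalent to
\[
\int_0^1\frac{\rho_0(r)}{r(\log1/r)^{1/2}}\,dr<\infty .
\]
By Fubini's theorem this is the condition $\int_0(\log1/\rho_0^{-1}(u))^{1/2}du<\infty$. It is equivalent to (iv), and also to the finiteness of the metric entropy integral of $(K,\rho)$. The Dudley--Fernique theorem \cite{F} states that a stationary Gaussian process on $R^d$, continuous in $L^2$, has a continuous version if and only if its entropy integral over the unit ball is finite. This gives the equivalence with (v).
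\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
Let $q_n=(2^n/\ell(2^n))^{1/2}$. By (\ref{kB}), condition (\ref{test}) states that
\[
\sum_n2^{n/2}\Big(\sum_{i\ge n}q_i\Big)^{1/2}<\infty .
\]
By subadditivity of the square root this is equivalent to $\sum_n(2^nq_n)^{1/2}<\infty$, that is, to
\[
\int_1^\infty(y\ell(y))^{-1/4}dy<\infty .
\]
By (\ref{sig}) and the substitution $y=\log(e/t)$, this is (\ref{simple}).
\end{proof}

\begin{remark}
The proof of Theorem \ref{t2} uses $Y$ only through its independence of $W$ and the bounds
\[
\sup_{t\in T}E|Y(t)|^2<\infty,\qquad E|Y(s)-Y(t)|^2\le C\sb^2(|s-t|).
\]
Hence the equivalence of (\ref{test}) with joint continuity persists for $X+U$, whenever $U$ is independent of $X$ and satisfies these two bounds. The process $U$ need not be Gaussian or have stationary increments.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Bar} Barlow, M. T. (1988). Necessary and sufficient conditions for the continuity of local time of L\'evy processes. \emph{Ann. Probab.} \textbf{16} 1389--1427.
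\bibitem{BH} Barlow, M. T. and Hawkes, J. (1985). Application de l'entropie m\'etrique \`a la continuit\'e des temps locaux des processus de L\'evy. \emph{C. R. Acad. Sci. Paris S\'er. I} \textbf{301} 237--239.
\bibitem{B69} Berman, S. M. (1969). Local times and sample function properties of stationary Gaussian processes. \emph{Trans. Amer. Math. Soc.} \textbf{137} 277--299.
\bibitem{B73} Berman, S. M. (1973). Local nondeterminism and local times of Gaussian processes. \emph{Indiana Univ. Math. J.} \textbf{23} 69--94.
\bibitem{CD} Cuzick, J. and DuPreez, J. P. (1982). Joint continuity of Gaussian local times. \emph{Ann. Probab.} \textbf{10} 810--817.
\bibitem{EK} Eisenbaum, N. and Kaspi, H. (2007). On the continuity of local times of Borel right Markov processes. \emph{Ann. Probab.} \textbf{35} 915--934.
\bibitem{F} Fernique, X. (1975). R\'egularit\'e des trajectoires des fonctions al\'eatoires gaussiennes. \emph{Lecture Notes in Math.} \textbf{480} 1--96. Springer, Berlin.
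\bibitem{GH} Geman, D. and Horowitz, J. (1980). Occupation densities. \emph{Ann. Probab.} \textbf{8} 1--67.
\bibitem{K85} Kahane, J.-P. (1985). \emph{Some Random Series of Functions}, 2nd ed. Cambridge Univ. Press.
\bibitem{Kchaos} Kahane, J.-P. (1985). Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} \textbf{9} 105--150.
\bibitem{Kauf} Kaufman, R. (1975). Fourier analysis and paths of Brownian motion. \emph{Bull. Soc. Math. France} \textbf{103} 427--432.
\bibitem{MR92} Marcus, M. B. and Rosen, J. (1992). Sample path properties of the local times of strongly symmetric Markov processes via Gaussian processes. \emph{Ann. Probab.} \textbf{20} 1603--1684.
\bibitem{MR13} Marcus, M. B. and Rosen, J. (2013). A sufficient condition for the continuity of permanental processes with applications to local times of Markov processes. \emph{Ann. Probab.} \textbf{41} 671--698.
\bibitem{MR15} Marcus, M. B. and Rosen, J. (2015). Necessary and sufficient conditions for the continuity of permanental processes associated with transient L\'evy processes. \emph{Electron. Commun. Probab.} \textbf{20} 1--6.
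\bibitem{Pitt} Pitt, L. D. (1978). Local times for Gaussian vector fields. \emph{Indiana Univ. Math. J.} \textbf{27} 309--330.
\bibitem{Xiao} Xiao, Y. (1997). H\"older conditions for the local times and the Hausdorff measure of the level sets of Gaussian random fields. \emph{Probab. Theory Related Fields} \textbf{109} 129--157.
\end{thebibliography}

\end{document}
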